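\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Sph}{\mathbb S^2}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
{\large\textbf{Sigma Model Dynamics of the Quantum Heisenberg Antiferromagnet: a Strong Approximation Uniform in the Wavelength}}
\end{center}
\begin{center}
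Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{0.4cm}
\begin{center}\textbf{Abstract}\end{center}

{\footnotesize We derive the $O(3)$ nonlinear sigma model, that is the wave map equation into the sphere, from the unitary dynamics of the nearest-neighbour quantum antiferromagnet of spin $S$. The N\'eel field varies over $L$ lattice spacings and is followed for the time a spin wave needs to travel this distance. In dimension $d\ge2$, for smooth topologically trivial textures, the mean square error is $O(S^{-1}+L^{-2})$, with no relation between $S$ and $L$. In dimension $d\geq3$ the estimate extends to positive temperature $\theta$, with an additional error $O(\theta)$. For the chain the approximation holds when $\log L\ll S$ and fails when $\log L\gg S$.

The Husimi function turns the quantum state into a random classical spin field, whose $L^2$ distance to the macroscopic solution is estimated with the help of the conserved energy. The zero-point and thermal contributions to this energy are far larger than the energy of the texture. They are subtracted exactly by means of reflection positivity.\par}

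\tableofcontents

\section{Introduction}

\subsection{Formulations of the problem}

Let $d\ge1$, let $L\geq4$ be even, and put $\e=1/L$ and $\Lambda=(\Z/L\Z)^d$. Each site $x$ carries a quantum spin $\mathbf S_x$ of size $S\in\{\frac12,1,\frac32,\dots\}$. We work with $s_x=\mathbf S_x/S$, so that
\begin{equation}\label{comm}
[s_x^\alpha,s_y^\beta]=\frac iS\,\delta_{xy}\sum_\gamma\epsilon_{\alpha\beta\gamma}s_x^\gamma,\qquad |s_x|^2=\kappa:=1+\frac1S .
\end{equation}
A state is a density matrix $\rho$ on $\bigotimes_{x}\mathbb C^{2S+1}$. It evolves by
\begin{equation}\label{vN}
\pa_t\rho_t=-iSL\,[H,\rho_t],\qquad H=\sum_b s_x\cdot s_y ,
\end{equation}
where $b=(x,y)$ runs over the $dL^d$ bonds $(x,x+e_j)$. For the physical Hamiltonian $J\sum_b\mathbf S_x\cdot\mathbf S_y$, $J>0$, the unit of time in \eqref{vN} is $L/(JS)$.

The expected macroscopic description is $s_x\approx\sigma_x\,n(t,\e x)+\e\,\ell(t,\e x)$, with $\sigma_x=(-1)^{x_1+\dots+x_d}$. The N\'eel field $n$ and the magnetization $\ell$ should solve, on $\T^d=\R^d/\Z^d$,
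\begin{equation}\label{sigma}
\pa_tn=4d\,\ell\times n,\qquad\pa_t\ell=n\times\Delta n,\qquad|n|=1,\quad n\cdot\ell=0 .
\end{equation}
Elimination of $\ell=n\times\pa_tn/(4d)$ gives the wave map equation
\[
\pa_t^2n-4d\,\Delta n=\big(4d\,|\nabla n|^2-|\pa_tn|^2\big)n .
\]

We compare \eqref{vN} with \eqref{sigma} through a third description. For $\omega\in\Sph$, let $P_\omega$ be the rank-one projection onto the coherent state defined by $(\omega\cdot s)P_\omega=P_\omega$. The \emph{Husimi function} of $\rho$ is
\begin{equation}\label{husimi}
\widetilde\rho(\omega)=(2S+1)^{L^d}\,\Tr\Big(\rho\bigotimes_xP_{\omega_x}\Big),\qquad\omega\in(\Sph)^\Lambda .
\end{equation}
It is a probability density with respect to the normalized uniform measure. We write $\E$ for the associated expectation, and call $u_x=\kappa\,\omega_x$ the \emph{Husimi field}.

\subsection{Physical context}

The reduction of a large-spin antiferromagnet to the sigma model is due to Haldane \cite{H1,H2}. It is the basis of his prediction of a gap in integer spin chains, and of the low-temperature theory of planar antiferromagnets \cite{CHN}. It extends to nonlinear textures the spin-wave theories of Anderson \cite{A} and of Halperin and Hohenberg \cite{HH}. These derivations are formal. To our knowledge, no proof has been given that the quantum dynamics follows \eqref{sigma} in the regime for which the reduction is intended, where the wavelength is arbitrarily large compared with the spin.

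The closest rigorous result is that of Fr\"ohlich, Knowles and Lenzmann \cite{FKL}. They show that, as $S\to\infty$, quantum spins follow the classical \emph{lattice} dynamics, uniformly in the volume, on bounded intervals of the microscopic time $Lt$. Equation \eqref{sigma} concerns microscopic times of order $L$, so their theorem applies to it only if $S\to\infty$ is taken before $L\to\infty$. Continuum equations for spins with mean-field or Kac interactions are derived in \cite{FKL,MPS}. The relative entropy method \cite{Y} reaches macroscopic times, but for Hamiltonian quantum systems it has required an ergodicity assumption \cite{NY}. In equilibrium much more is known: reflection positivity yields N\'eel order at low temperature for $d\ge3$, and in the ground state for $d=2$ and $S\geq1$ \cite{DLS,NP,KLS}.

The difficulty is one of energy scales. A texture of wavelength $L$ has energy of order $L^{-2}$ per site, whereas the zero-point energy is of order $1/S$ per site. When $L^2\gg S$, the motion to be described carries a vanishing fraction of the energy of the fluctuations, and the ground state is not known explicitly.

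Our strategy has a parallel in the work of Athanassoulis, Paul, Pezzotti and Pulvirenti \cite{APPP} on the Hartree equation. They obtain strong convergence by comparing the classical solution with the Husimi function, which is nonnegative and almost solves the nonlinear equation. The $L^2$ estimate does not close by itself, and positivity allows them to bound the remaining large-momentum term by the conserved energy. Our estimate has a similar structure. Here the remaining term is a quadratic spin current, which carries a factor $L$. Pointwise positivity controls it only when $S\gg L^2$ (Remark \ref{naive}). To remove this restriction we use a second positivity property: the energy of a Husimi field stays above the \emph{exact} equilibrium level when an arbitrary Euclidean motion is inserted on each bond. This combines the Gaussian domination of \cite{FSS,DLS} with a diamagnetic inequality of the kind obtained by reflection in \cite{BFS,L2}, and it is proved by the method of \cite{DLS}. What appears to be new is its use as the coercivity estimate in a dynamical argument. The relative energy itself is modelled on \cite{Y} and on the weak--strong uniqueness proof for wave maps in \cite{St}.

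\subsection{Notation}

We write $\av X=\Tr\rho X$. For matrices on $\R^3$, $|\cdot|$ is the operator norm. Functions on $\T^d$ are identified with their values at the points $\e x$, and $\Delta_\e$ is the nearest-neighbour Laplacian of mesh $\e$. For lattice fields we set $(a,a')=\sum_xa_x\cdot a'_x$ and
\[
(Aa)_x=\sum_{y\sim x}(a_x+a_y),\qquad\text{so that}\qquad(a,Aa')=\sum_b(a_x+a_y)\cdot(a'_x+a'_y).
\]

The temperature is $\theta\ge0$, in units of $JS^2$. Let $\Ent(\rho)=-\Tr\rho\log\rho$ and $F_\theta=-\theta\log\Tr e^{-H/\theta}$, with $F_0$ the lowest eigenvalue of $H$. The excess free energy
\[
\cG(\rho)=\Tr\rho H-\theta\Ent(\rho)-F_\theta\ \ge0
\]
is conserved by \eqref{vN}. Constants $C$ never depend on $S$, $L$, $\theta$ or the state.

\subsection{Organization of the paper}

The results are stated and discussed in Section \ref{s2}. Section \ref{s3} contains the reflection argument, and Section \ref{s4} turns it into estimates on the Husimi field. Section \ref{s5} compares the sigma model with the classical lattice equation. The theorem is proved in Section \ref{s6}. The two appendices deal with the initial data and with the chain.

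\section{The main result}\label{s2}

\subsection{Statement of the result}

For a state $\rho$ and a field $m:\Lambda\to\R^3$, define
\begin{align}
\cN[\rho,m]&=\tfrac12\,\E\sum_x|u_x-m_x|^2,\label{defN}\\
\cF[\rho,m]&=\cG(\rho)-(Am,\av s)+\tfrac12(m,Am),\label{defF}\\
\cD[\rho,m]&=\e^d\big(L^2\cF[\rho,m]+\cN[\rho,m]\big).\label{defD}
\end{align}
We shall see that $\cF\ge0$. To a solution of \eqref{sigma} we associate
\begin{equation}\label{ansatz}
m_x(t)=\sigma_x\,n(t,\e x)+\e\,\ell(t,\e x),\qquad\cD(t)=\cD[\rho_t,m(t)] .
\end{equation}

\begin{teo}\label{main}
Let $(n,\ell)$ be a smooth solution of \eqref{sigma} on $[0,T]$. There is a constant $C$, depending only on $d$ and $\sup_{t\le T}(\|n(t)\|_{C^4}+\|\ell(t)\|_{C^3})$, such that for every $S$, every even $L\ge4$, every $\theta\ge0$ and every solution $\rho_t$ of \eqref{vN},
\begin{equation}\label{stab}
\cD(t)\le e^{Ct}\big(\cD(0)+L^{-4}\big),\qquad0\le t\le T .
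\end{equation}
In particular, at time $t$,
\begin{multline}\label{obs}
\e^d\sum_x\E\,|\sigma_xu_x-n|^2+\e^d\sum_{x,j}\big|L\av{s_x+s_{x+e_j}}-2\ell+\sigma_x\pa_jn\big|^2\\
\le Ce^{Ct}\big(\cD(0)+L^{-2}\big),
\end{multline}
and the same bound holds for $\e^d\sum_x|\sigma_x\av{s_x}-n|^2$.
\end{teo}

The hypothesis that $\cD(0)$ is small is met by the simplest preparation: bring the system to equilibrium in a weak external field, and switch the field off at $t=0$. Put
\begin{equation}\label{eta}
\eta=\begin{cases}S^{-1}\log L+\theta L\log L,&d=1,\\ S^{-1}+\theta\log L,&d=2,\\ S^{-1}+\theta,&d\ge3.\end{cases}
\end{equation}

\begin{prop}\label{data}
Let $n_0,\ell_0$ be smooth, with $|n_0|=1$ and $n_0\cdot\ell_0=0$. Put $m=\sigma n_0+\e\ell_0$ and
\[
B=Am+\e^2m=4d\,\e\,\ell_0+\sigma\e^2(n_0-\Delta n_0)+O(\e^3).
\]
Let $\rho_0$ be the Gibbs state of $H-\sum_xB_x\cdot s_x$ at temperature $\theta$, or any ground state if $\theta=0$. If $n_0=Ue_3$ for a smooth map $U:\T^d\to SO(3)$, then
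\begin{equation}\label{databound}
\cD[\rho_0,m]\le C(\eta+L^{-4}).
\end{equation}
For arbitrary $n_0$, the same holds with an additional factor $\log L$ on the right. The constant depends only on $d$, $n_0$ and $\ell_0$.
\end{prop}

The map $U$ exists whenever $n_0$ is homotopic to a constant, hence always for $d=1$. For such data the error in \eqref{obs} is at most $Ce^{Ct}(\eta+L^{-2})$. The logarithm in $\eta$ for the chain reflects a real obstruction.

\begin{prop}\label{chain}
Let $d=1$, and let $\rho$ be any state with $L(\av H-F_0)\le E$. If $L>ES+2\pi$, then for $\alpha=1,2,3$,
\[
\Big(\e\sum_x|\av{s^\alpha_x}|\Big)^2\le\frac{4\pi S}{\log\big(L/(ES+2\pi)\big)} .
\]
\end{prop}

\noindent\textbf{Remarks.}
\begin{itemize}
\item For $d\geq2$ and $\theta=0$ the limits $L\to\infty$ and $S\to\infty$ may be taken in either order, or jointly in any way. For $d\ge3$ one may let $L\to\infty$ at fixed $S$ and $\theta$, and the remaining error is $O(S^{-1}+\theta)$. No ergodicity assumption is made.

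\item The order $1/S$ in \eqref{obs} is optimal. Indeed $|u_x|=\kappa$ and $|\E u_x|=|\av{s_x}|\le1$, so the variance of $u_x$ is at least $2/S$ in every state.

\item For the chain at $\theta=0$, the sigma model is valid when $\log L/S\to0$. When $\log L/S\to\infty$, Proposition \ref{chain} shows that no state with the energy of a texture carries a N\'eel field. The threshold agrees, up to the constant in the exponent, with the correlation length $e^{\pi S}$ predicted in \cite{H1,H2}.

\item We do not prove an exact limit at fixed $S$. There one expects \eqref{sigma} with renormalized coefficients, and our estimate does not identify them. It is informative only for large $S$ and small $\theta$.
\end{itemize}

\subsection{Remarks on the initial data and on the method}

\begin{rem}
The smallness of $\cD(0)$ follows from weak convergence together with convergence of the energy. Let $L,S\to\infty$. Suppose that, at $t=0$ and for all smooth $\phi$,
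\[
\e^d\sum_x\phi\cdot\sigma_x\av{s_x}\to\int\phi\cdot n_0,\qquad\e^d\sum_x\phi\cdot L\av{s_x}\to\int\phi\cdot\ell_0 ,
\]
and that $\e^{d-2}\cG(\rho_0)\to\mathcal E:=\int(\frac12|\nabla n_0|^2+2d|\ell_0|^2)$. By \eqref{field} below, $\e^{d-2}(Am,\av s)$ and $\e^{d-2}(m,Am)$ both tend to $2\mathcal E$. Hence $\e^{d-2}\cF\to0$. Also $\e^d\cN=\frac12\kappa^2+\frac12\e^d(m,m)-\e^d(m,\av s)\to0$. Thus $\cD(0)\to0$.
\end{rem}

\begin{rem}\label{naive}
Put $w=u-m$. The pointwise bound $|w_x\times w_y|\le|w_x||w_x+w_y|$ would allow us to run the proof of Section \ref{s6} with $\frac12\E\sum_b|w_x+w_y|^2$ in place of $\cF$. However, $\av{s_x\cdot s_y}\ge-\kappa$ gives $\E|u_x+u_y|^2\ge2\kappa/S$ in every state. The resulting functional can therefore be small only if $S\gg L^2$.
\end{rem}

\section{The antiferromagnet and its deformations}\label{s3}

A \emph{deformation} assigns to each bond a rotation $R_b\in SO(3)$ and a vector $h_b\in\R^3$. Its Hamiltonian is
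\[
H(R,h)=\sum_b\Big(\tfrac12|R_bs_x+s_y-h_b|^2-\kappa\Big),
\]
and $H(1,0)=H$ by \eqref{comm}. The case $R=1$ of the next lemma is the Gaussian domination of Dyson, Lieb and Simon \cite{DLS}.

\begin{lemma}[Gaussian domination with rotations]\label{GD}
For every deformation and every $\theta>0$,
\[
\Tr e^{-H(R,h)/\theta}\le\Tr e^{-H/\theta}.
\]
\end{lemma}

\begin{proof}
We first recall the inequality of \cite{DLS}. Let $K_\pm$, $X_i$, $Y_i$ be Hermitian matrices of the same size, let a bar denote entrywise conjugation, and set
\[
Z(K_-,X;K_+,Y)=\Tr\exp\Big(-K_-\otimes1-1\otimes\overline{K_+}-\tfrac12\sum_i\big(X_i\otimes1-1\otimes\overline{Y_i}\big)^2\Big).
\]
Then
\begin{equation}\label{CS}
Z(K_-,X;K_+,Y)^2\le Z(K_-,X;K_-,X)\,Z(K_+,Y;K_+,Y).
\end{equation}
Indeed, apply the Trotter formula with $N$ steps. If $\gamma$ is the standard Gaussian measure, then
\[
e^{-(X_i\otimes1-1\otimes\overline{Y_i})^2/2N}=\int e^{i\xi X_i/\sqrt N}\otimes\overline{e^{i\xi Y_i/\sqrt N}}\,d\gamma(\xi).
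\]
The $N$-th approximant thus has the form $\int\Phi_{K_-,X}\overline{\Phi_{K_+,Y}}$, where each $\Phi$ is a trace over one factor and the integral is over all the Gaussian variables. The Cauchy--Schwarz inequality gives \eqref{CS}.

Call a bond \emph{deformed} if $(R_b,h_b)\ne(1,0)$. Reversing the orientation of a bond amounts to replacing $(R_b,h_b)$ by $(R_b^T,R_b^Th_b)$, so orientations play no role. Fix $M>0$. Among the deformations with all $|h_b|\le M$, choose a maximizer of $\Tr e^{-H(R,h)/\theta}$ with the least number of deformed bonds. It suffices to show that this number is zero.

Suppose that some bond is deformed. Let $\vartheta$ be the reflection through the midplane of this bond. It exchanges two halves $\Lambda_-$ and $\Lambda_+$ of the torus, and the bonds joining them are of the form $\{x,\vartheta x\}$. Let $N_-$, $N_+$ and $N_0\ge1$ be the numbers of deformed bonds inside $\Lambda_-$, inside $\Lambda_+$ and between the two.

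In the standard basis, the rotation by $\pi$ about the second axis maps $s$ to $-\overline s$. Apply it at all sites of $\Lambda_+$. For $x\in\Lambda_-$, the spins at $x$ and $\vartheta x$ are then represented by $s_x\otimes1$ and $-1\otimes\overline{s_x}$. On a crossing bond,
\[
R_bs_x+s_{\vartheta x}-h_b=(R_bs_x-h_b)\otimes1-1\otimes\overline{s_x}.
\]
Up to a fixed factor, the partition function is therefore of the form $Z(K_-,X;K_+,Y)$. Here $K_\pm$ collect the bonds inside $\Lambda_\pm$, while $X_i$ and $Y_i$ are the components of $\theta^{-1/2}(R_bs_x-h_b)$ and $\theta^{-1/2}s_x$.

Consider the first factor on the right of \eqref{CS}. Its crossing terms are $\frac12|R_b(s_x+s_{\vartheta x})|^2=\frac12|s_x+s_{\vartheta x}|^2$, so they are undeformed. In $\Lambda_-$ it has the original deformation, and in $\Lambda_+$ the mirror image of it, with $h$ replaced by $-h$. It is thus the partition function of an admissible deformation with $2N_-$ deformed bonds. Likewise, the second factor belongs to one with $2N_+$ deformed bonds. By \eqref{CS} both are maximizers. Since $\min(2N_-,2N_+)<N_-+N_++N_0$, this contradicts minimality.
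\end{proof}

The following consequence, also from \cite{DLS}, is needed only in the appendices.

\begin{lemma}\label{mode}
Let $g:\Lambda\to\R$ satisfy $\sum_xg_x^2=1$ and $Ag=ag$ with $a>0$. Let $X=\sum_xg_xs_x^\alpha$. Then, for $\mu\in\R$ and $\theta>0$,
\begin{gather}
\Tr e^{-(H-\mu X)/\theta}\le e^{\mu^2/(2a\theta)}\Tr e^{-H/\theta},\qquad H-F_0\ge\mu X-\frac{\mu^2}{2a},\label{mode1}\\
\|[X,[X,H]]\|\le2(4d-a)S^{-2}.\label{mode2}
\end{gather}
\end{lemma}

\begin{proof}
For $h_b=\mu a^{-1}(g_x+g_y)e_\alpha$ we have $H(1,h)=H-\mu X+\mu^2/(2a)$. Lemma \ref{GD} and its limit $\theta\to0$ give \eqref{mode1}. Since $s_x^\alpha+s_y^\alpha$ commutes with $s_x\cdot s_y$ and with $s^\alpha_x$,
\[
[X,[X,s_x\cdot s_y]]=S^{-2}(g_x-g_y)^2\sum_{\beta\ne\alpha}s_x^\beta s_y^\beta .
\]
Finally $\|s_x^\beta\|=1$ and $\sum_b(g_x-g_y)^2=4d-a$.
\end{proof}

\section{The Husimi field and its dynamics}\label{s4}

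With $d\omega$ the normalized measure on $\Sph$, coherent states satisfy \cite{L1}
\[
(2S+1)\int P_\omega\,d\omega=1,\qquad(2S+1)\int\kappa\,\omega\,P_\omega\,d\omega=s .
\]
Consequently,
\begin{equation}\label{moments}
\E u_x=\av{s_x},\qquad\E\,u_x^\alpha u_y^\beta=\av{s_x^\alpha s_y^\beta}\quad(x\ne y),\qquad|u_x|=\kappa .
\end{equation}
If each spin of the state is rotated by some $U_x\in SO(3)$, the Husimi field becomes $(U_xu_x)_x$ in law and the entropy is unchanged.

The Husimi field obeys the classical lattice equation exactly in the mean.

\begin{lemma}\label{hdyn}
Along a solution of \eqref{vN},
\begin{equation}\label{meaneq}
\frac d{dt}\,\E u_x=L\,\E\big[(Au)_x\times u_x\big].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{comm}, $iSL[H,s_x]=L\sum_{y\sim x}s_y\times s_x$. Now use \eqref{moments} and $u_x\times u_x=0$.
\end{proof}

We next express Lemma \ref{GD} in terms of $u$. Put
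\[
\cZ(\rho)=dL^d\kappa^2+\theta\Ent(\rho)+F_\theta .
\]
By \eqref{moments}, $\av{H(R,h)}=\E\sum_b(\frac12|R_bu_x+u_y-h_b|^2-\kappa^2)$. The Gibbs variational principle and Lemma \ref{GD} give $\av{H(R,h)}-\theta\Ent(\rho)\ge F_\theta$, and this persists at $\theta=0$. Hence, for every state and every deformation,
\begin{equation}\label{floor}
\tfrac12\,\E\sum_b|R_bu_x+u_y-h_b|^2\ge\cZ(\rho).
\end{equation}
On the other hand, with $w=u-m$, definition \eqref{defF} reads
\begin{equation}\label{Fw}
\cF[\rho,m]=\tfrac12\,\E\sum_b|w_x+w_y|^2-\cZ(\rho).
\end{equation}
Since $h$ is arbitrary, \eqref{floor} also holds with $w$ in place of $u$. We write $\bar w=\E w$.

\begin{lemma}[Energy bounds]\label{key}
Let $\rho$ be any state and $m$ any field, and let $\cF=\cF[\rho,m]$, $\cN=\cN[\rho,m]$. Then
\begin{equation}\label{lin}
\tfrac12\sum_b|\bar w_x+\bar w_y|^2\le\cF .
\end{equation}
For all vectors $a_b\in\R^3$,
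\begin{equation}\label{current}
L\,\Big|\E\sum_ba_b\cdot(w_x\times w_y)\Big|\le\max_b|a_b|\;\big(L^2\cF+d\,\cN\big).
\end{equation}
For every field $k$,
\begin{equation}\label{shift}
\cF[\rho,m+k]\le2\cF+\sum_b|k_x+k_y|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{floor} to $w$ with $R_b=1$ and $h_b=\bar w_x+\bar w_y$. In view of \eqref{Fw}, this is \eqref{lin}.

For \eqref{current} we may assume $|a_b|\le1$. Take $h=0$, and let $R_b$ be the exponential of the map $v\mapsto\pm\e\,a_b\times v$. Then $|R_bv-v\mp\e a_b\times v|\le\frac12\e^2|v|$. Pointwise on $(\Sph)^\Lambda$,
\begin{align*}
\tfrac12|R_bw_x+w_y|^2-\tfrac12|w_x+w_y|^2&=w_y\cdot(R_b-1)w_x\\
&\le\pm\e\,a_b\cdot(w_x\times w_y)+\tfrac14\e^2\big(|w_x|^2+|w_y|^2\big).
\end{align*}
As $\widetilde\rho\ge0$, we may integrate this inequality. Summing over $b$ and using \eqref{floor} and \eqref{Fw}, we get
\[
0\le\cF\pm\e\,\E\sum_ba_b\cdot(w_x\times w_y)+d\e^2\cN .
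\]
Multiplication by $L^2$ gives \eqref{current}.

Finally,
\[
\cF[\rho,m+k]=\cF-\sum_b(k_x+k_y)\cdot(\bar w_x+\bar w_y)+\tfrac12\sum_b|k_x+k_y|^2,
\]
and \eqref{shift} follows from \eqref{lin}.
\end{proof}

\section{Sigma model evolution}\label{s5}

For smooth data, \eqref{sigma} has a unique smooth solution on some time interval, and this solution is global when $d=1$; see \cite{SS}. We only need to know that \eqref{ansatz} nearly solves the lattice equation appearing in \eqref{meaneq}.

\begin{lemma}[Consistency]\label{cons}
Let $m$ be given by \eqref{ansatz}, and put $f=Am$ and $r=\pa_tm-L\,f\times m$. For all bonds $(x,y)$ and all $t\le T$,
\[
|m_x-m_y|\le C,\qquad|f_x-f_y|\le C\e^2,\qquad|r_x|\le C\e^2,\qquad|r_x+r_y|\le C\e^3 .
\]
\end{lemma}

\begin{proof}
Since $\sigma_y=-\sigma_x$ for neighbours,
\begin{equation}\label{field}
f=4d\,\e\,\ell-\sigma\e^2\Delta_\e n+\e^3\Delta_\e\ell .
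\end{equation}
The first two bounds follow. By \eqref{sigma}, $\pa_tm=4d\,\sigma\,\ell\times n+\e\,n\times\Delta n$. Expanding $Lf\times m$, we obtain
\[
r=\sigma\e^2\big(\Delta_\e n\times\ell-\Delta_\e\ell\times n\big)+\e\,n\times(\Delta-\Delta_\e)n-\e^3\Delta_\e\ell\times\ell .
\]
The last two terms are $O(\e^3)$. The coefficient of $\sigma\e^2$ is bounded and changes by $O(\e)$ across a bond.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s6}

Let $\cF$, $\cN$ and $w$ refer to the pair $(\rho_t,m(t))$. Inserting $u=m+w$ in \eqref{meaneq}, we find
\begin{equation}\label{expand}
\frac d{dt}\av s=L\Big(f\times m+f\times\bar w+(A\bar w)\times m+\E\big[(Aw)\times w\big]\Big).
\end{equation}
For a field $a$, set
\[
\cQ(a)=\E\big(a,(Aw)\times w\big)=\E\sum_b(a_y-a_x)\cdot(w_x\times w_y).
\]

We begin with the $L^2$ distance. By \eqref{moments}, $\cN=\frac12L^d\kappa^2-(m,\av s)+\frac12(m,m)$. Therefore
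\[
\frac{d\cN}{dt}=-(\pa_tm,\bar w)-\Big(m,\frac d{dt}\av s\Big).
\]
The first and third terms of \eqref{expand} are orthogonal to $m$ at each site, and $m\cdot(f\times\bar w)=-\bar w\cdot(f\times m)$. Thus
\begin{equation}\label{dN}
\frac{d\cN}{dt}=-(r,\bar w)-L\,\cQ(m).
\end{equation}
The term $L\cQ(m)$ cannot be bounded by $\cN$ uniformly in $L$. This is where the energy is needed.

Since $\cG(\rho_t)$ is constant and $A$ is symmetric, \eqref{defF} gives
\[
\frac{d\cF}{dt}=-(\pa_tm,A\bar w)-\Big(f,\frac d{dt}\av s\Big).
\]
The first two terms of \eqref{expand} are orthogonal to $f$ at each site, and $f\cdot((A\bar w)\times m)=-(A\bar w)\cdot(f\times m)$. Thus
\begin{equation}\label{dF}
\frac{d\cF}{dt}=-(r,A\bar w)-L\,\cQ(f).
\end{equation}

We now estimate the four terms. By \eqref{current} and Lemma \ref{cons},
\[
L|\cQ(m)|+L^3|\cQ(f)|\le C\big(L^2\cF+\cN\big).
\]
By Jensen's inequality, \eqref{lin} and Lemma \ref{cons},
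\begin{align*}
|(r,\bar w)|&\le\cN+\tfrac12\sum_x|r_x|^2\le\cN+CL^d\e^4,\\
L^2|(r,A\bar w)|&\le L^2\cF+\tfrac12L^2\sum_b|r_x+r_y|^2\le L^2\cF+CL^d\e^4 .
\end{align*}
Combining these bounds with \eqref{dN} and \eqref{dF}, we arrive at
\[
\frac{d\cD}{dt}\le C(\cD+\e^4),
\]
and Gronwall's lemma yields \eqref{stab}.

To obtain \eqref{obs}, note that \eqref{defN} and \eqref{lin} give
\[
\e^d\sum_x\E|w_x|^2+\e^d\sum_b|L(\bar w_x+\bar w_y)|^2\le2\cD .
\]
Moreover $\sigma_xm_x=n+O(\e)$ and $L(m_x+m_{x+e_j})=2\ell-\sigma_x\pa_jn+O(\e)$. The last assertion of the theorem follows from Jensen's inequality. \qed

\appendix

\section{Admissible initial data: proof of Proposition \ref{data}}

Up to a constant independent of $\rho$,
\[
\cD[\rho,m]=\e^{d-2}\Big(\Tr\rho\Big(H-\sum_xB_x\cdot s_x\Big)-\theta\Ent(\rho)\Big).
\]
Hence $\rho_0$ minimizes $\cD[\,\cdot\,,m]$, and it is enough to exhibit one trial state. The minimum is continuous in $\theta\ge0$, so we may assume $\theta>0$. Let $\rho_\theta$ be the Gibbs state of $H$, and $\av\cdot_\theta$ its expectation. It is invariant under translations and global rotations. Put
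\[
O=\e^d\sum_x\sigma_xs_x,\qquad\eta'=\eta+\e^4 .
\]

\medskip\noindent\textbf{Step 1: N\'eel order.} We follow \cite{DLS,NP} to show that
\begin{equation}\label{LRO}
\av{|O|^2}_\theta\ge\kappa-C\eta .
\end{equation}
Take $X$ as in Lemma \ref{mode}. In an eigenbasis of $H$, let $p_i$ be the Gibbs weights, $z_{ij}=\log(p_i/p_j)$, and $\nu_{ij}=|X_{ij}|^2(p_i-p_j)/z_{ij}\geq0$, extended by continuity when $z_{ij}=0$. The expansion of \eqref{mode1} to second order in $\mu$ gives $\sum\nu_{ij}\le\theta/a$. By \eqref{mode2},
\[
\sum\nu_{ij}z_{ij}^2=\theta^{-1}\av{[X,[H,X]]}_\theta\le\frac{8d}{\theta S^2}.
\]
Using $z\coth z\le1+|z|$ and the Cauchy--Schwarz inequality, we get
\[
\av{X^2}_\theta=\sum\nu_{ij}\,\frac{z_{ij}}2\coth\frac{z_{ij}}2\le\frac\theta a+\frac1S\sqrt{\frac{2d}a}.
\]
The eigenvalues of $A$ are $a(k)=2\sum_j(1-\cos k_j)\ge4|k|^2/\pi^2$, for $k\in2\pi\e\Z^d\cap(-\pi,\pi]^d$. Its kernel is spanned by $\sigma$. Summation over $\alpha$ and over a real orthonormal eigenbasis gives
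\[
\kappa\le\av{|O|^2}_\theta+C\e^d\sum_{k\ne0}\Big(\frac\theta{|k|^2}+\frac1{S|k|}\Big)\le\av{|O|^2}_\theta+C\eta .
\]

\medskip\noindent\textbf{Step 2: breaking the symmetry.} We construct a state $\rho'$ whose Husimi field satisfies, with $w^0_x=u_x-\sigma_xe_3$,
\begin{equation}\label{broken}
\e^{d-2}\cG(\rho')\le C\eta',\qquad\max_x\E|w^0_x|^2\le C\eta' .
\end{equation}
As in \cite{KT}, we act on the symmetric state with a function of the order parameter. Define $\lambda$ by
\[
\lambda^{-1}=\e^{d-1}S^{-1}+\theta\e^{d-2}+\e^5 .
\]
Then $\log\lambda\le5\log L$ and $\lambda^{-1}\log L\le C\eta'$. If $\lambda<1$, then $\eta'$ is bounded from below and $\rho'=\rho_\theta$ satisfies \eqref{broken}. Otherwise we set
\[
K=e^{\lambda(O^3-1)/2}\le1,\qquad p=\av{K^2}_\theta,\qquad\rho'=p^{-1}K\rho_\theta K ,
\]
where $O^3$ is the third component of $O$.

To bound $p$ from below, we condition the Husimi field of $\rho_\theta$ at the origin. The cap $\mathcal C=\{\omega\in\Sph:\omega^3\ge1-2/\lambda\}$ has measure $1/\lambda$, and the mean of $\omega^3$ over it is $1-1/\lambda$. Let $\Pi=(2S+1)\int_{\mathcal C}P_\omega\,d\omega$, acting at the site $0$. Then $0\le\Pi\le1$, $\Pi$ commutes with $O^3$, and $\av\Pi_\theta=1/\lambda$.

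For $x\ne0$, rotation invariance and \eqref{moments} give $\E[u_x\,|\,\omega_0]=\kappa^{-1}\av{s_0\cdot s_x}_\theta\,\omega_0$. Hence
\[
\lambda\av{\Pi s_x^3}_\theta=(1-\lambda^{-1})\,\kappa^{-1}\av{s_0\cdot s_x}_\theta .
\]
This also holds for $x=0$, because the reduced state of one spin is maximally mixed and $\Tr P_\omega s=\omega$. By translation invariance and \eqref{LRO},
\[
\lambda\av{\Pi O^3}_\theta=(1-\lambda^{-1})\,\kappa^{-1}\av{|O|^2}_\theta\ge1-\lambda^{-1}-C\eta .
\]
Jensen's inequality now gives $p\ge\av{\Pi K^2}_\theta\ge\lambda^{-1}e^{-1-C\lambda\eta}$, and so
\begin{equation}\label{pbound}
\lambda^{-1}\log(1/p)\le C\eta' .
\end{equation}

The function $\mu\mapsto\log\av{e^{\mu(O^3-1)}}_\theta$ is convex and vanishes at $0$. Its derivative at $\lambda$ is $\Tr\rho'O^3-1$. Thus $1-\Tr\rho'O^3\le\lambda^{-1}\log(1/p)$. In the state $\rho'$ we therefore have
\[
\e^d\sum_x\E|w^0_x|^2=\kappa^2+1-2\Tr\rho'O^3\le C\eta' .
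\]
Since $\rho'$ is invariant under the translations that preserve $\sigma$, the quantity $\E|w_x^0|^2$ depends only on $\sigma_x$. This proves the second bound in \eqref{broken}.

For the first bound, observe that $\rho'$ has the same spectrum as
\[
\rho^\sharp=p^{-1}\rho_\theta^{1/2}K^2\rho_\theta^{1/2}\le p^{-1}\rho_\theta .
\]
The logarithm is operator monotone and $-\theta\log\rho_\theta=H-F_\theta$. Hence
\[
\theta\Ent(\rho')=\theta\Ent(\rho^\sharp)\ge\Tr\rho^\sharp H-F_\theta+\theta\log p .
\]
Because $\rho_\theta$ commutes with $H$, we have $\Tr\rho^\sharp H=\Tr\rho'K^{-1}HK=\Tr\rho'KHK^{-1}$. Conjugation by $K$ fixes $s_x^3s_y^3$. On a bond it multiplies $s_x^+s_y^-$ and $s_x^-s_y^+$ by $e^{\tau\sigma_x}$ and $e^{-\tau\sigma_x}$, where $s^\pm=s^1\pm is^2$ and $\tau=\lambda\e^d/S\le\e$. It follows that
\begin{align*}
\cG(\rho')&\le\theta\log(1/p)+\Tr\rho'\Big(H-\tfrac12KHK^{-1}-\tfrac12K^{-1}HK\Big)\\
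&=\theta\log(1/p)-(\cosh\tau-1)\sum_b\Tr\rho'\big(s_x^1s_y^1+s_x^2s_y^2\big).
\end{align*}
By \eqref{moments}, each term of the last sum has modulus at most $\E|w_x^0||w_y^0|\le C\eta'$. Since $\theta\e^{d-2}\le\lambda^{-1}$, \eqref{pbound} completes the proof of \eqref{broken}.

\medskip\noindent\textbf{Step 3: local frames.} Let $\hat m=m/|m|$, where $|m|^2=1+\e^2|\ell_0|^2$, and let $v_x=\sigma_x\hat m_x$. Then $|v_x-n_0(\e x)|\le C\e$. We choose $U_x\in SO(3)$ with $U_xe_3=v_x$, and put
\[
W=\e^{d-2}\sum_b|U_x-U_y|^2 .
\]
If $n_0=Ue_3$, let $U_x$ be $U(\e x)$ followed by the smallest rotation taking $n_0(\e x)$ to $v_x$. Then $W\le C$.

In general we use an averaging argument of the type in \cite{HKL}. For $q\in\Sph$ different from all the $v_x$, take an orthogonal matrix of determinant $-1$ sending $e_3$ to $q$. Let $U_x$ be this matrix followed by the reflection in the plane $(v_x-q)^\perp$. Then $U_xe_3=v_x$, and on each bond
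\[
|U_x-U_y|\le C\min\big(1,\e/|v_x-q|\big).
\]
The mean over $q$ of the square of the right side is at most $C\e^2\log L$. So $W\le C\log L$ for some $q$.

\medskip\noindent\textbf{Step 4: the trial state.} Let $\rho''$ be obtained from $\rho'$ by rotating the spin at $x$ by $U_x$. In this state $u-\hat m$ has the law of $(U_xw_x^0)_x$. Hence $\e^d\cN[\rho'',\hat m]\le C\eta'$. With $R_b=U_y^TU_x$, \eqref{Fw} gives
\[
\cF[\rho'',\hat m]=\tfrac12\,\E\sum_b|R_bw_x^0+w_y^0|^2-\cZ(\rho').
\]
By \eqref{floor}, the same expression with $R_b^T$ in place of $R_b$ is nonnegative. We add it, and use
\[
\tfrac12|Rw+w'|^2+\tfrac12|R^Tw+w'|^2=|w+w'|^2-(R-1)w'\cdot(R-1)w .
\]
Since $A(\sigma e_3)=0$, we have $\cF[\rho',\sigma e_3]=\cG(\rho')$. Therefore, by \eqref{broken},
\[
\e^{d-2}\cF[\rho'',\hat m]\le2\e^{d-2}\cG(\rho')+W\max_x\E|w_x^0|^2\le C(1+W)\eta' .
\]
Finally, $k=m-\hat m=(1-|m|^{-1})m$ satisfies $|k_x|\le C\e^2$, and $|k_x+k_y|\le C\e^3$ on bonds. By \eqref{shift} and \eqref{defN},
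\[
\cD[\rho'',m]\le2\cD[\rho'',\hat m]+C\e^4\le C(1+W)\eta' .
\]
Together with Step 3, this proves both assertions. \qed

\section{The chain: proof of Proposition \ref{chain}}

The argument is that of Pitaevskii and Stringari \cite{PS} and Shastry \cite{Sh}, who combine the uncertainty principle with a bound on the susceptibility. To extend it from ground states to states of low energy, we first prove the operator inequality
\begin{equation}\label{opineq}
X^2\le\frac2a(H-F_0)+\frac1S\sqrt{\frac{2(4d-a)}a}
\end{equation}
for $X$ as in Lemma \ref{mode}.

By \eqref{mode1}, $2zX-z^2\le\frac2a(H-F_0)$ for all real $z$. Fix $v>0$, multiply on both sides by $G_z=(2\pi v)^{-1/4}e^{-(X-z)^2/4v}$, and integrate over $z$. The left side becomes $X^2-v$. In an eigenbasis of $X$ one checks that $\int G_zHG_z\,dz$ is the mean of $e^{i\xi X}He^{-i\xi X}$ over a centred Gaussian variable $\xi$ of variance $1/(4v)$. By Taylor's formula and \eqref{mode2}, this mean is at most $H+(4d-a)/(4vS^2)$. Optimizing in $v$ gives \eqref{opineq}.

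Now let $d=1$ and, by symmetry, $\alpha=3$. Put $M=\e\sum_x|\av{s_x^3}|$, and choose signs $\phi_x$ with $\phi_x\av{s_x^3}\geq0$. For $k=2\pi j\e$, $1\le j\le L/4$, let $g$ be either of the functions $\sqrt{2\e}\cos kx$ and $\sqrt{2\e}\sin kx$. Define
\[
X_g=\sum_xg_xs_x^1,\qquad Y_g=\sum_x\phi_xg_xs_x^2 .
\]
Here $Ag=ag$ with $a=2+2\cos k\ge2$ and $4-a\le k^2$. So \eqref{opineq} gives $\av{X_g^2}\le E/L+k/S$.

By \eqref{comm}, the sum of $\av{[X_g,Y_g]}$ over the two choices of $g$ equals $2iM/S$. The Cauchy--Schwarz inequality then yields
\[
\frac{M^2}{S^2}\le2\Big(\frac EL+\frac kS\Big)\sum_g\av{Y_g^2}.
\]
As $k$ varies, the functions $g$ form an orthonormal family. The sum of all the $\av{Y_g^2}$ is therefore at most $\sum_x\av{(s_x^2)^2}\le L$. We conclude that
\[
M^2\sum_{1\le j\le L/4}\frac1{ES+2\pi j}\le2S .
\]
The sum on the left is at least $\frac1{2\pi}\log\big(L/(ES+2\pi)\big)$, which proves the proposition. \qed

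\begin{thebibliography}{99}
\bibitem{A} P. W. Anderson, \emph{An approximate quantum theory of the antiferromagnetic ground state}, Phys. Rev. 86 (1952), 694--701.
\bibitem{APPP} A. Athanassoulis, T. Paul, F. Pezzotti, M. Pulvirenti, \emph{Strong semiclassical approximation of Wigner functions for the Hartree dynamics}, Rend. Lincei Mat. Appl. 22 (2011), 525--552.
\bibitem{BFS} D. Brydges, J. Fr\"ohlich, E. Seiler, \emph{On the construction of quantized gauge fields. I}, Ann. Physics 121 (1979), 227--284.
\bibitem{CHN} S. Chakravarty, B. I. Halperin, D. R. Nelson, \emph{Two-dimensional quantum Heisenberg antiferromagnet at low temperatures}, Phys. Rev. B 39 (1989), 2344--2371.
\bibitem{DLS} F. J. Dyson, E. H. Lieb, B. Simon, \emph{Phase transitions in quantum spin systems with isotropic and nonisotropic interactions}, J. Stat. Phys. 18 (1978), 335--383.
\bibitem{FKL} J. Fr\"ohlich, A. Knowles, E. Lenzmann, \emph{Semi-classical dynamics in quantum spin systems}, Lett. Math. Phys. 82 (2007), 275--296.
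\bibitem{FSS} J. Fr\"ohlich, B. Simon, T. Spencer, \emph{Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. 50 (1976), 79--95.
\bibitem{H1} F. D. M. Haldane, \emph{Continuum dynamics of the 1-D Heisenberg antiferromagnet: identification with the O(3) nonlinear sigma model}, Phys. Lett. A 93 (1983), 464--468.
\bibitem{H2} F. D. M. Haldane, \emph{Nonlinear field theory of large-spin Heisenberg antiferromagnets}, Phys. Rev. Lett. 50 (1983), 1153--1156.
\bibitem{HH} B. I. Halperin, P. C. Hohenberg, \emph{Hydrodynamic theory of spin waves}, Phys. Rev. 188 (1969), 898--918.
\bibitem{HKL} R. Hardt, D. Kinderlehrer, F.-H. Lin, \emph{Existence and partial regularity of static liquid crystal configurations}, Comm. Math. Phys. 105 (1986), 547--570.
\bibitem{KLS} T. Kennedy, E. H. Lieb, B. S. Shastry, \emph{Existence of N\'eel order in some spin-1/2 Heisenberg antiferromagnets}, J. Stat. Phys. 53 (1988), 1019--1030.
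\bibitem{KT} T. Koma, H. Tasaki, \emph{Symmetry breaking and finite-size effects in quantum many-body systems}, J. Stat. Phys. 76 (1994), 745--803.
\bibitem{L1} E. H. Lieb, \emph{The classical limit of quantum spin systems}, Comm. Math. Phys. 31 (1973), 327--340.
\bibitem{L2} E. H. Lieb, \emph{Flux phase of the half-filled band}, Phys. Rev. Lett. 73 (1994), 2158--2161.
\bibitem{MPS} M. Moser, A. Prets, W. L. Spitzer, \emph{Time evolution of spin waves}, Phys. Rev. Lett. 83 (1999), 3542--3545.
\bibitem{NY} B. Nachtergaele, H.-T. Yau, \emph{Derivation of the Euler equations from quantum dynamics}, Comm. Math. Phys. 243 (2003), 485--540.
\bibitem{NP} E. J. Neves, J. F. Perez, \emph{Long range order in the ground state of two-dimensional antiferromagnets}, Phys. Lett. A 114 (1986), 331--333.
\bibitem{PS} L. Pitaevskii, S. Stringari, \emph{Uncertainty principle, quantum fluctuations, and broken symmetries}, J. Low Temp. Phys. 85 (1991), 377--388.
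\bibitem{Sh} B. S. Shastry, \emph{Bounds for correlation functions of the Heisenberg antiferromagnet}, J. Phys. A 25 (1992), L249--L253.
\bibitem{SS} J. Shatah, M. Struwe, \emph{Geometric Wave Equations}, Courant Lecture Notes 2, 1998.
\bibitem{St} M. Struwe, \emph{Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality}, Comm. Pure Appl. Math. 52 (1999), 1179--1188.
\bibitem{Y} H.-T. Yau, \emph{Relative entropy and hydrodynamics of Ginzburg--Landau models}, Lett. Math. Phys. 22 (1991), 63--80.
\end{thebibliography}

\end{document}
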